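\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\sP}{\mathsf P}
\newcommand{\sI}{\mathsf I}
\newcommand{\sS}{\mathsf S}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\mf}{mf}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\rank}{rank}
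\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Rank bounds for matrix factorizations]{Exponential rank bounds for matrix factorizations via abstract reflection functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the size of a reduced graded matrix factorization of a complex cubic or quartic form is at least exponential in the codimension of the singular locus. In particular, on every smooth cubic or quartic hypersurface, the rank of a non-split vector bundle without intermediate cohomology is at least exponential in the dimension. In these degrees this establishes the exponential growth conjectured by Buchweitz, Greuel, and Schreyer, although with a smaller base than they predict.

The main new tool is an inequality saying that the mass of a matrix factorization, taken with respect to a Gepner stability condition, cannot decrease under restriction to a hyperplane. The stability conditions are built from reflection functors with coefficients in a stable category.
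\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Eis80} Eisenbud described the maximal Cohen--Macaulay modules over a hypersurface ring by means of \emph{matrix factorizations}. For a form $W$ of degree $d\geq2$ in $S=\CC[x_1,\dots,x_n]$, these are pairs of homogeneous $s\times s$ matrices with $pq=qp=W\cdot\mathrm{id}$. The factorization is \emph{reduced} if all entries vanish at the origin, and $s$ is its \emph{size}. Let $c$ be the codimension in $\CC^n$ of the critical locus of $W$, and put
\[
m=\lceil c/2\rceil .
\]
For quadrics, factorizations are governed by Clifford modules \cite{BEH87,Kno87}, and the least positive size of a reduced one is $2^{m-1}$.

Buchweitz, Greuel, and Schreyer \cite{BGS87} conjectured that no irreducible form does better than a quadric: reduced factorizations should have size at least $2^{m-1}$, and non-free maximal Cohen--Macaulay modules should have rank at least $2^{m-2}$. For a smooth projective hypersurface this is a splitting criterion for bundles without intermediate cohomology. Bundles of rank two and three have been studied in detail \cite{Kle78,MRR07,Tri17}, and Erman \cite{Erm21} proved the conjecture for generic forms of a given strength in sufficiently many variables. A theorem of Bruns \cite{Bru81} gives a lower bound which is linear in $c$. To our knowledge, no better order of growth was known for all factorizations of all smooth forms of any one degree $d\geq3$.

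\emph{Our purpose is to prove that the growth is exponential for all cubics and all quartics.} The lower bounds of Theorem~\ref{thm:main} are as follows.
\[
\begin{array}{c|c|c|c}
 & d=3 & d=4 & \text{conjectured}\\ \hline
\text{size of a reduced factorization} & 3^{(m-1)/2} & 2^{(m-2)/2} & 2^{m-1}\\
\text{rank of a non-free module} & 3^{(m-3)/2} & 2^{(m-5)/2} & 2^{m-2}
\end{array}
\]
They involve no genericity assumption and no condition on the degrees of the entries. They determine the logarithm of the least size up to a constant factor, and they imply similar bounds on complete intersections. The conjecture itself remains open: our bases are $\sqrt3$ and $\sqrt2$ instead of $2$, and the theorem does not cover $d\geq5$.

Let us indicate where the difficulty lies. A factorization $X$ has a supertrace $Z(X)\in\ZZ[\zeta]$, where $\zeta=e^{2\pi i/d}$, and $Z(X)$ is a signed sum of $2s$ roots of unity. The topology of the Milnor fiber forces $Z(X)$ to be divisible by $(1-\zeta)^m$. For $d=3,4$ this makes $s$ large, \emph{unless $Z(X)=0$}, and nothing prevents the supertrace from vanishing. A stability condition with central charge $Z$ cuts $X$ into pieces whose supertraces are non-zero. These pieces may have larger size than $X$. We show that the sum of the absolute values of their supertraces, the \emph{mass} of $X$, is nevertheless at most $2s$.

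This requires stability conditions on a whole flag of linear sections, and we obtain them from quiver representations. Adding a summand $x^d$ to a form amounts, for suitable gradings, to passing from a stable category $\cC$ to the category $\cC^Q$ of representations in $\cC$ of a quiver of type $A_{d-1}$. Groth and \v{S}\v{t}ov\'{\i}\v{c}ek \cite{GS16} showed that the reflection functors of \cite{BGP73} exist for arbitrary stable coefficients, and are natural in the coefficients. Thus $\cC^Q$ has one system of coordinates for each sequence of reflections. We estimate the real and imaginary parts of a central charge by using two such systems at once.

Stability conditions with central charge $Z$ were conjectured by Toda \cite{Tod14}, and their existence is not new. Aravena, Liu, and Tevelev \cite{ALT26} recently constructed them by tensoring with $A_{d-1}$, coarsening the grading, and taking hyperplane sections; see also \cite{Ope26,Wu26}. Our construction has the same three stages. We give it in full, by way of reflection functors, because we need its precise behavior along a flag. Products of stability conditions appear earlier in \cite{Liu21,HKS21}. The passage to linear sections uses a method of Polishchuk \cite{Pol07}, as in Li's work on projective varieties \cite{Li26}. The use of topological $K$-theory goes back to \cite{ABS64} for quadrics, and was extended to other singularities in \cite{Bro16}. The contribution of this paper is the mass inequality (Theorem~\ref{thm:restriction}) and the rank bounds which follow from it.

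In \S\S\ref{sec:stab}--\ref{sec:reflection} we fix notation for stability conditions and reflection functors. In \S\ref{sec:mf} we recall matrix factorizations and lay out the strategy. The stability conditions are constructed in \S\S\ref{sec:products}--\ref{sec:gepner}. In \S\ref{sec:mass} we prove the mass inequality, and in \S\ref{sec:lens} the divisibility of supertraces. In \S\ref{sec:main} we combine the two and draw some consequences.

\section{Review of stability conditions}\label{sec:stab}

By a \textbf{stable category} we mean a small, idempotent complete, $\CC$-linear stable $\infty$-category. Equivalently, one may work with pretriangulated dg categories. The symbol $\Hom$ refers to the homotopy category. A \textbf{filtration} of $X$ with factors $G_1,\dots,G_r$ is a sequence $0=X_0\to\dots\to X_r=X$ in which $X_{k-1}\to X_k$ has cone $G_k$. The following notions are due to Bridgeland \cite{Bri07}.

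A \textbf{slicing} $\cP$ of $\cC$ consists of full additive subcategories $\cP(\phi)$, $\phi\in\RR$, such that $\cP(\phi+1)=\cP(\phi)[1]$, such that $\Hom(\cP(\phi),\cP(\psi))=0$ for $\phi>\psi$, and such that every object has a filtration with non-zero factors $E_k\in\cP(\phi_k)$, where $\phi_1>\dots>\phi_r$. This \textbf{HN filtration} is unique. The non-zero objects of $\cP(\phi)$ are \textbf{semistable of phase} $\phi$. For an interval $I$, the objects all of whose HN phases lie in $I$ form an extension closed subcategory $\cP(I)$. Slicings carry the generalized metric
\[
\dist(\cP,\cP')=\inf\{\varepsilon\geq0\mid \cP(\phi)\subseteq\cP'[\phi-\varepsilon,\phi+\varepsilon]\text{ for all }\phi\}.
\]

\begin{defn}
A \textbf{pre-stability condition} $\sigma=(Z,\cP)$ consists of a slicing and a homomorphism $Z\colon K_0(\cC)\to\CC$ such that $Z(E)\in\RR_{>0}e^{i\pi\phi}$ whenever $E$ is semistable of phase $\phi$. The \textbf{mass} of an object $X$ with HN factors $E_k$ is
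\[
\mass(X)=\sum_k|Z(E_k)|.
\]
Suppose that $K_0(\cC)$ is free of finite rank, and fix a norm on $K_0(\cC)\otimes\RR$. Then $\sigma$ is a \textbf{stability condition} with \textbf{support constant} $K$ if $\|E\|\leq K|Z(E)|$ for all semistable $E$.
\end{defn}

The \textbf{rotation} of $\sigma$ by $a\in\RR$ has central charge $e^{-i\pi a}Z$ and slicing $\phi\mapsto\cP(\phi+a)$. An autoequivalence $\Phi$ \textbf{raises phases by} $a$ if $Z\circ\Phi=e^{i\pi a}Z$ and $\Phi\cP(\phi)=\cP(\phi+a)$ for all $\phi$.

\begin{thm}[{\cite[Lemma~6.4]{Bri07}, \cite[Theorem~1.2]{Bay19}}]\label{thm:deform}
Let $K_0(\cC)$ be free of finite rank, with a fixed norm.
\begin{enumerate}
\item Two stability conditions with the same central charge are equal if their slicings have distance less than $1$.
\item For every $K$ there is $\eta>0$ with the following property. If $(Z,\cP)$ has support constant $K$, then every path $Z_t$ which starts at $Z$ and satisfies $\|Z_t-Z\|<\eta$ lifts to a continuous path of stability conditions $(Z_t,\cP_t)$ starting at $(Z,\cP)$.
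\end{enumerate}
\end{thm}

\section{Reflection functors and total stability conditions}\label{sec:reflection}

Let $Q$ be a Dynkin quiver. We write $\cC^Q$ for the stable category of $Q$-shaped diagrams in $\cC$, and $\cD_Q=D^b(\CC)^Q$ for the bounded derived category of finite-dimensional representations. Each $E\in\cC$ defines an exact functor $E\otimes-\colon D^b(\CC)\to\cC$, and hence a functor $E\otimes-\colon\cD_Q\to\cC^Q$. These functors identify $\cC\otimes\cD_Q$ with $\cC^Q$.

Let $\sP_j,\sI_j,\sS_j$ be the indecomposable projective, injective, and simple representations at a vertex $j$. By the pointwise formulas for Kan extensions, the evaluation functor $X\mapsto X_j$ on $\cC^Q$ has left adjoint $-\otimes\sP_j$ and right adjoint $-\otimes\sI_j$. Since $Q$ is acyclic, $X$ has a filtration with factors $X_j\otimes\sS_j$, and $K_0(\cC^Q)=K_0(\cC)\otimes K_0(\cD_Q)$.

The next theorem was proved for stable derivators in \cite{GS16}. The version for stable $\infty$-categories can be found in \cite{DJW21}.

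\begin{thm}\label{thm:GS}
Let $Q'$ arise from $Q$ by reversing the arrows at a source $q$. There is an equivalence $s_q^-\colon\cC^Q\to\cC^{Q'}$ which replaces $X_q$ by the cone of $X_q\to\bigoplus_{q\to j}X_j$. Its inverse $s_q^+$ is the dual construction at the sink $q$ of $Q'$. Both are natural with respect to exact functors in $\cC$.
\end{thm}

By naturality, every composite $R$ of reflection functors and shifts satisfies
\begin{equation}\label{eq:natural}
R(E\otimes M)\cong E\otimes RM,\qquad E\in\cC,\ M\in\cD_Q.
\end{equation}

A stability condition on $\cD_Q$ is \textbf{total} if all indecomposable objects are semistable. We denote it by $(z,\theta)$, where $z$ is the central charge and $\theta(M)$ is the phase of an indecomposable object $M$. Up to shift there are only finitely many such objects. The only requirements are thus that $z(M)\in\RR_{>0}e^{i\pi\theta(M)}$, that $\theta(M[1])=\theta(M)+1$, and that $\theta$ weakly increases along non-zero morphisms.

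\begin{lem}\label{lem:chart}
Let $(z,\theta)$ be total and let $a\in\RR$. There is a composite $R_a\colon\cD_Q\to\cD_{Q_a}$ of reflection functors and shifts under which the indecomposable objects with phase in $(a,a+1]$ correspond to the indecomposable representations of $Q_a$.
\end{lem}

\begin{proof}
Let $U$ be the set of isomorphism classes of indecomposables with $\theta>a$. For a composite $R$, let $V_R$ be the set of those $M$ for which $RM=N[k]$ with $N$ an indecomposable representation and $k\geq0$. If $R$ is a large shift, then $U\subseteq V_R$ and $V_R\setminus U$ is finite. It suffices to modify $R$ until $V_R=U$.

Let $M\in V_R\setminus U$ and $RM=N[k]$. Then $N$ receives a non-zero map from an indecomposable projective, which in turn contains the simple representation $\sS_q$ at some sink $q$. Hence $\theta(R^{-1}\sS_q)\leq\theta(M)\leq a$. The functor $s_q^+$ sends $\sS_q$ to $\sS_q[-1]$, and it sends all other indecomposable representations to representations \cite{BGP73}. Replacing $R$ by $s_q^+R$ therefore removes just $R^{-1}\sS_q$ from $V_R$, and this object is not in $U$. We conclude by induction.
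\end{proof}

\begin{notn}
By Theorem~\ref{thm:GS}, the same composite $R_a$ is defined on $\cC^Q$. We write $X^a_j=(R_aX)_j$. We denote by $\sP^a_j,\sI^a_j,\sS^a_j\in\cD_Q$ the preimages of the projective, injective, and simple representations of $Q_a$. Their phases lie in $(a,a+1]$. By \eqref{eq:natural} we have $(E\otimes M)^a_j\cong E\otimes M^a_j$ and
\begin{equation}\label{eq:adjoint}
\Hom(E,X^a_j)\cong\Hom(E\otimes\sP^a_j,X),\qquad
\Hom(X^a_j,E)\cong\Hom(X,E\otimes\sI^a_j).
\end{equation}
Moreover, $X$ has a filtration with factors $X^a_j\otimes\sS^a_j$. In particular,
\begin{equation}\label{eq:class}
[X]=\sum_j[X^a_j]\otimes[\sS^a_j]\qquad\text{for every }a\in\RR.
\end{equation}
\end{notn}

\section{Matrix factorizations in commutative algebra}\label{sec:mf}

From now on we fix $d\geq2$ and $\zeta=e^{2\pi i/d}$. Let $S$ be a polynomial ring graded by a finitely generated abelian group $L$. We assume given a surjection $\deg\colon L\to\ZZ$ with finite kernel under which all variables have degree one. Let $0\neq W\in S_h$ with $\deg h=d$. Except in \S\ref{sec:gepner}, only $L=\ZZ$ will occur. We call $W$ \textbf{smooth} if the origin is its only critical point.

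A \textbf{factorization} of $W$ is a diagram of finitely generated graded modules
\[
X=\bigl(X^0\xrightarrow{\,p\,}X^1\xrightarrow{\,q\,}X^0(h)\bigr)
\]
in which both composites are multiplication by $W$. It is a \textbf{matrix factorization} if the modules are free. Matrix factorizations form a pretriangulated dg category $\mf^L(W)$ with $[2]=(h)$. Its homotopy category is Krull--Schmidt, and hence idempotent complete. A reduced matrix factorization of positive size is a non-zero object, since all entries of a null-homotopic endomorphism vanish at the origin.

We use the following standard facts; see \cite{BDFIK16} for the first and \cite{Dyc11,PV16,BFK14} for the other two.
\begin{itemize}
\item[(M1)] Every factorization has a finite resolution by matrix factorizations. Its totalization is an object of $\mf^L(W)$ which depends functorially on the factorization, and short exact sequences give triangles. For the inclusion $\iota$ of a linear subspace, restriction of scalars defines a right adjoint $\iota_*$ of the pullback $\iota^*$.
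\item[(M2)] If $W$ is smooth, then $\mf^L(W)$ is a smooth and proper dg category. It is generated as a thick subcategory by the twists of the residue field $\mathsf k$. If $x_1,\dots,x_n$ are homogeneous coordinates and $W=\sum x_jg_j$, then $\mathsf k$ is, up to twist and shift, the tensor product of the factorizations $(x_j,g_j)$ of size one.
\item[(M3)] If $W$ is smooth and $L'=(L\oplus\ZZ)/(h,-d)$, then the external tensor product induces an equivalence $\mf^L(W)\otimes\mf^\ZZ(x^d)\simeq\mf^{L'}(W+x^d)$.
\end{itemize}

For $X^0=\bigoplus_jS(l_j)$ and $X^1=\bigoplus_jS(l'_j)$ we set
\[
K_X(t)=\sum_jt^{\deg l_j}-\sum_jt^{\deg l'_j}\ \in\ \ZZ[t]/(t^d-1),\qquad Z(X)=K_X(\zeta).
\]
The class $K_X$ vanishes on contractible objects and is additive on cones, so it is defined on $K_0$. It is multiplicative for tensor products and unchanged by restriction to linear subspaces.

The case of one variable is treated in \cite{Tak05} and \cite[\S2]{Tod14}. The category $\mf^\ZZ(x^d)$ is equivalent to $\cD_Q$ for $Q$ of type $A_{d-1}$, and its Serre functor is $(-1)[1]$. Its indecomposable objects are
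\[
M_{j,l}=\bigl(S(j-l)\xrightarrow{x^l}S(j)\xrightarrow{x^{d-l}}S(j-l+d)\bigr),\qquad j\in\ZZ,\quad 0<l<d.
\]
The central charge $Z$ and the phases
\begin{equation}\label{eq:onevariable}
\theta(M_{j,l})=\frac{2j-l}{d}-\frac12
\end{equation}
define a total stability condition, for which the twist $(1)$ raises phases by $2/d$.

Singular forms will be reduced to smooth ones by the following observation.

\begin{lem}\label{lem:bertini}
Let the critical locus of $W$ have codimension $c$ in $\CC^n$. For a general flag $V_1\subset\dots\subset V_c\subseteq\CC^n$ with $\dim V_j=j$, all forms $W|_{V_j}$ are smooth.
\end{lem}

\begin{proof}
The singular locus of the scheme $\{W=0\}\subseteq\mathbb P^{n-1}$ has dimension $n-c-1$. A general $\mathbb P^{j-1}$ with $j\leq c$ misses it, and meets the smooth locus transversally by Bertini's theorem.
\end{proof}

The proof of the main theorem now has four steps.
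\begin{enumerate}
\item Use reflection functors to pass from a stability condition on $\cC$ to one on $\cC^Q$ (Theorem~\ref{thm:product}). By (M3), this takes care of Fermat forms.
\item Realize $W$ as a linear section of a Fermat form, and induce compatible pre-stability conditions on all smooth linear sections (Theorem~\ref{thm:gepner}).
\item Show that mass does not decrease as we restrict along a flag, and compute it on the final line (Corollary~\ref{cor:masssize}).
\item Bound the central charges of semistable objects from below by a divisibility argument (Proposition~\ref{prop:divisible}).
\end{enumerate}

\section{Products of stability conditions via reflection functors}\label{sec:products}

In this section $K_0(\cC)$ is free of finite rank, $\sigma=(Z,\cP)$ is any stability condition on $\cC$, and $(z,\theta)$ is a total stability condition on $\cD_Q$. We look for a stability condition on $\cC^Q$ in which central charges multiply and phases add.

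\begin{defn}
Let $\tau=(Z\otimes z,\cT)$ be a stability condition on $\cC^Q$. Its \textbf{defect} is the least $\varepsilon\in[0,\infty]$ such that
\[
\cP(\phi)\otimes M\subseteq\cT[\phi+\theta(M)-\varepsilon,\ \phi+\theta(M)+\varepsilon]
\]
for all $\phi$ and all indecomposable $M$. If the defect is zero, then $\tau$ is a \textbf{product} of $\sigma$ and $(z,\theta)$.
\end{defn}

\begin{lem}\label{lem:amplitude}
If $\tau$ has defect at most $\varepsilon$ and $X\in\cT[\alpha,\beta]$, then
\[
X^a_j\in\cP[\alpha-\theta(\sI^a_j)-\varepsilon,\ \beta-\theta(\sP^a_j)+\varepsilon]
\subseteq\cP[\alpha-a-1-\varepsilon,\ \beta-a+\varepsilon].
\]
\end{lem}

\begin{proof}
Let $E\in\cP(\psi)$. By \eqref{eq:adjoint}, we have $\Hom(E,X^a_j)=0$ if $\psi+\theta(\sP^a_j)-\varepsilon>\beta$, and $\Hom(X^a_j,E)=0$ if $\psi+\theta(\sI^a_j)+\varepsilon<\alpha$. Apply this to the first and the last HN factor of $X^a_j$.
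\end{proof}

In each of the next two proofs we use \eqref{eq:class} twice, with $a=-\frac12$ and with $a=0$.

\begin{prop}\label{prop:gap}
If the defect of $\tau$ is at most $\frac14$, then it is zero.
\end{prop}

\begin{proof}
Let $E$ be semistable and $M$ indecomposable. After rotating the three stability conditions compatibly, we may assume that both have phase $0$. Then $E\otimes M\in\cT[-\frac14,\frac14]$, and there is a triangle
\[
X\to E\otimes M\to Y,\qquad X\in\cT(0,\tfrac14],\quad Y\in\cT[-\tfrac14,0].
\]
By Lemma~\ref{lem:amplitude}, both $X^a_j$ and $Y^a_j$ lie in $\cP[-a-\frac32,-a+\frac12]$.

First let $a=-\frac12$. Then $R_aM$ is a representation, so $E\otimes M^a_j\in\cP(0)$. The object $X^a_j$ is an extension of this object by $Y^a_j[-1]\in\cP[-2,0]$. Hence $X^a_j\in\cP[-1,0]$ and $\im Z(X^a_j)\leq0$. As $\re z(\sS^a_j)\geq0$, formula \eqref{eq:class} gives
\[
(\im Z\otimes\re z)(X)\leq0.
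\]

Now let $a=0$. Then $R_0M[1]$ is a representation, and all $\im z(\sS^0_j)$ are non-negative. Since $\im z(M)=0$, we have $M^0_j=0$ whenever $\im z(\sS^0_j)>0$. For these $j$ it follows that $X^0_j\cong Y^0_j[-1]$. Hence $X^0_j\in\cP[-\frac32,-\frac12]$ and $\re Z(X^0_j)\leq0$. This time \eqref{eq:class} gives
\[
(\re Z\otimes\im z)(X)\leq0.
\]

The sum of the two inequalities is $\im(Z\otimes z)(X)\leq0$, which forces $X=0$. Thus $E\otimes M\in\cT[-\frac14,0]$. Its central charge is real, so it lies in $\cT(0)$.
\end{proof}

\begin{lem}\label{lem:support}
There is at most one product of $\sigma$ and $(z,\theta)$. It has support constant $K/\min_M|z(M)|$, where $M$ runs over the indecomposables and $K$ is independent of $(z,\theta)$.
\end{lem}

\begin{proof}
Let $\cT,\cT'$ be the slicings of two products, and let $X\in\cT(\phi)$. By Lemma~\ref{lem:amplitude},
\[
X^0_j\otimes\sS^0_j\in\cT'[\phi+\theta(\sS^0_j)-\theta(\sI^0_j),\ \phi+\theta(\sS^0_j)-\theta(\sP^0_j)].
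\]
These objects are the factors of a filtration of $X$. The finitely many values of $\theta$ which occur lie in $(0,1]$. Hence $\dist(\cT,\cT')<1$, and Theorem~\ref{thm:deform}(i) gives uniqueness.

Let $\nu$ be the number of indecomposable representations of $Q$, and put $\gamma=1/(2\nu)$. We rotate $(z,\theta)$ so that all values of $\theta$ have distance at least $\gamma$ from $\ZZ$. Given a semistable $X\in\cC^Q$, we then rotate $\sigma$ so that $X$ has phase $0$. Lemma~\ref{lem:amplitude} yields
\[
X^{-1/2}_j\in\cP[-\tfrac12,\tfrac12]\qquad\text{and}\qquad X^0_j\in\cP[-1+\gamma,-\gamma].
\]
The first of these shows that $(\re Z\otimes\re z)(X)\geq0$. Using the second, we obtain
\begin{align*}
|(Z\otimes z)(X)|&=(\re Z\otimes\re z)(X)-(\im Z\otimes\im z)(X)\\
&\geq\sin^2(\pi\gamma)\sum_j\mass(X^0_j)\,|z(\sS^0_j)|.
\end{align*}
The classes $[\sS^0_j]$ belong to the finite set of roots of $Q$. So \eqref{eq:class} and the support property of $\sigma$ bound $\|X\|$ by a constant multiple of $\sum_j\mass(X^0_j)$, with a constant independent of $(z,\theta)$.
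\end{proof}

\begin{thm}\label{thm:product}
The product of $\sigma$ and $(z,\theta)$ exists.
\end{thm}

\begin{proof}
After a rotation, $\theta$ takes no value in $\frac12+\ZZ$. For $t\in[0,1]$ put $z_t=\re z+it\im z$. Then $z_t(M)\neq0$ for all indecomposable $M$, and $\theta=\theta_1$ extends to a continuous family of phase functions $\theta_t$. Since $\theta(M)\leq\theta(N)$ implies $\theta_t(M)\leq\theta_t(N)$, each $(z_t,\theta_t)$ is total.

For $t=0$ and $a=-\frac12$, all representations of $Q_a$ have phase $0$. Let $\cT_0(\phi)$ consist of those $X$ with $X^a_j\in\cP(\phi)$ for all $j$. Each t-structure $(\cP(>\phi),\cP(\leq\phi))$ induces a pointwise t-structure on $\cC^{Q_a}$. This gives the required vanishing of morphisms, and truncating $X$ at the finitely many HN phases of the objects $X^a_j$ gives an HN filtration. So $\cT_0$ is a slicing. Since
\[
(Z\otimes z_0)(X)=\sum_jz_0(\sS^a_j)\,Z(X^a_j)\qquad\text{with }z_0(\sS^a_j)>0,
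\]
the pair $(Z\otimes z_0,\cT_0)$ is a stability condition. It is a product by \eqref{eq:natural}.

By Lemma~\ref{lem:support}, all products of $\sigma$ with some $(z_t,\theta_t)$ have a common support constant. Theorem~\ref{thm:deform}(ii) therefore provides $\delta>0$ such that a product at any time $t_0$ extends to a continuous path of stability conditions with central charges $Z\otimes z_t$, for $t_0\leq t\leq\min(t_0+\delta,1)$. The defect with respect to $(z_t,\theta_t)$ is continuous along this path and vanishes at $t_0$. By Proposition~\ref{prop:gap} it vanishes throughout. We reach $t=1$ in finitely many steps.
\end{proof}

\begin{cor}\label{cor:symmetry}
Let $\Phi,\Psi,\Theta$ be autoequivalences of $\cC,\cD_Q,\cC^Q$ such that $\Theta(E\otimes M)\cong\Phi E\otimes\Psi M$ for all $E$ and $M$. If $\Phi$ and $\Psi$ raise phases by $\alpha$ and $\beta$, then $\Theta$ raises the phases of the product by $\alpha+\beta$.
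\end{cor}

\begin{proof}
The claim about central charges can be checked on the classes $[E\otimes M]$. The slicing $\phi\mapsto\Theta\cT(\phi-\alpha-\beta)$ then defines a second product, so it equals $\cT$ by Lemma~\ref{lem:support}.
\end{proof}

\section{Gepner stability conditions on linear sections}\label{sec:gepner}

We return to matrix factorizations, so that $Z$ is again the supertrace. Let $F_N=u_1^d+\dots+u_N^d$. Let $L_N$ be the abelian group generated by the degrees $e_1,\dots,e_N$ of the variables, subject to $de_1=\dots=de_N$. We write $\cF_N=\mf^{L_N}(F_N)$.

\begin{prop}\label{prop:fermat}
There is a stability condition $(Z,\cP_N)$ on $\cF_N$ for which each twist $(l)$, $l\in L_N$, raises phases by $2\deg(l)/d$.
\end{prop}

\begin{proof}
For $N=1$ we use \eqref{eq:onevariable}. For $N>1$, (M3) identifies $\cF_N$ with $(\cF_{N-1})^Q$, where $Q$ has type $A_{d-1}$. In particular $K_0(\cF_N)$ is free of finite rank. We take the product provided by Theorem~\ref{thm:product}. Its central charge is $Z$ by multiplicativity. On an external tensor product, the twist $(e_j)$ acts on one of the two factors, so Corollary~\ref{cor:symmetry} applies.
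\end{proof}

The next lemma is a variant of \cite[Theorem~2.1.2]{Pol07}.

\begin{lem}\label{lem:induce}
Let $\Phi\colon\cC\to\cC'$ be an exact $\CC$-linear functor between smooth and proper stable categories. Assume that it has a left adjoint $\Psi$ whose image generates $\cC$ as a thick subcategory. Let $(Z',\cP')$ be a pre-stability condition on $\cC'$ such that $\Phi\Psi\cP'(\phi)\subseteq\cP'(\geq\phi)$ for all $\phi$. Then $Z'\circ\Phi$ and $\cP(\phi)=\Phi^{-1}\cP'(\phi)$ form a pre-stability condition on $\cC$.
\end{lem}

\begin{proof}
The adjunction extends to ind-completions, where both functors preserve colimits. By the generation hypothesis, $\Phi$ detects zero objects in $\Ind\cC$.

Fix $\phi$. Let $\cU'\subseteq\Ind\cC'$ and $\cU\subseteq\Ind\cC$ be the closures of $\cP'(>\phi)$ and of $\Psi\cP'(>\phi)$ under colimits and extensions. These are aisles of t-structures \cite[Proposition~1.4.4.11]{Lur17}, and $\cP'(\leq\phi)\subseteq\cU'^\perp$. We have $\Phi\cU\subseteq\cU'$ by the hypothesis on $\Phi\Psi$, and $\Phi(\cU^\perp)\subseteq\cU'^\perp$ by adjunction.

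Let $X'\to X\to X''$ be the truncation triangle of an object $X\in\cC$. Its image under $\Phi$ is then the HN truncation of $\Phi X$ at $\phi$, and so lies in $\cC'$. Hence $\bigoplus_k\Hom(Y,X'[k])$ is finite-dimensional for $Y$ in the image of $\Psi$, and therefore for all $Y\in\cC$. As $\cC$ is smooth, this implies $X'\in\cC$ \cite[Lemma~2.8]{TV07}. Thus also $X''\in\cC$.

Since $\Phi$ detects zero objects, $\Phi X\in\cP'(>\phi)$ implies $X\in\cU$, and $\Phi X\in\cP'(\leq\phi)$ implies $X\in\cU^\perp$. This gives the vanishing of morphisms required of $\cP$. HN filtrations are obtained from the above triangles, by induction on the number of HN factors of $\Phi X$. The other axioms are inherited from $\cC'$.
\end{proof}

Call a non-zero linear subspace $V\subseteq\CC^N$ \textbf{good} if $F_N|_V$ is smooth. Put
\[
\beta=\frac12-\frac1d,\qquad\text{so that}\qquad 1-\zeta^{-1}=2\sin(\pi/d)\,e^{i\pi\beta}.
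\]

\begin{thm}[compare \cite{ALT26}]\label{thm:gepner}
There are pre-stability conditions $(Z,\cP_V)$ on the categories $\mf^\ZZ(F_N|_V)$, for all good subspaces $V$, with the following properties.
\begin{enumerate}
\item The twist $(1)$ raises phases by $2/d$.
\item If $\iota\colon V'\to V$ is the inclusion of a good hyperplane, then $\iota_*\cP_{V'}(\phi)\subseteq\cP_V(\phi+\beta)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\pi^*\colon\cF_N\to\mf^\ZZ(F_N)$ coarsen the grading. It has a right adjoint given by $(\pi_*X)_l=X_{\deg l}$, and
\[
\pi_*\bigl((\pi^*Y)(k)\bigr)\cong\bigoplus_{\deg l=k}Y(l),\qquad Z(\pi_*X)=d^{N-1}Z(X).
\]
Let $\kappa\colon V\to\CC^N$ be the inclusion, and let $r$ be its codimension. We apply Lemma~\ref{lem:induce} to $\Phi_V=\pi_*\kappa_*$ and its left adjoint $\Psi_V=\kappa^*\pi^*$.

The Koszul resolution of the coordinate ring of $V$ shows that $\Phi_V\Psi_VY$ has a filtration whose factors are of the form $Y(l)[k]$, with $0\leq k\leq r$ and $\deg l=-k$. If $Y\in\cP_N(\phi)$, then such a factor has phase $\phi+k(1-2/d)\geq\phi$.

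For the generation hypothesis, choose coordinates $y_j,x_k$ on $\CC^N$ with $V=\{x=0\}$, and write $F_N=\sum y_jg_j+\sum x_kh_k$. By (M2), the pullback $\kappa^*\mathsf k$ is, up to twist and shift, the tensor product of the residue field $\mathsf k_V$ of $V$ with the factorizations $(0,h_k|_V)$. The $h_k$ act as zero on $\mathsf k_V$. So $\kappa^*\mathsf k$ is a non-zero direct sum of twists and shifts of $\mathsf k_V$, and its twists generate by (M2).

Next we compute the central charge. For a finitely generated graded module $M$ over a polynomial ring in $n$ variables, consider the Laurent polynomial
\[
k_M(t)=(1-t^{-1})^n\sum_j\dim(M_j)\,t^{-j}.
\]
It is additive on exact sequences and equals $t^j$ for $M=S(j)$. By (M1), every factorization $X$ satisfies $K_X\equiv k_{X^0}-k_{X^1}$ modulo $t^d-1$. Hence $Z(\kappa_*X)=(1-\zeta^{-1})^rZ(X)$, and $Z\circ\Phi_V$ is a positive multiple of $e^{i\pi r\beta}Z$.

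It now follows from Lemma~\ref{lem:induce} that $Z$ and
\[
\cP_V(\phi)=\Phi_V^{-1}\cP_N(\phi+r\beta)
\]
form a pre-stability condition. Property (i) holds because $\Phi_V(X(1))\cong(\Phi_VX)(e_1)$, and (ii) holds because $\Phi_{V'}\cong\Phi_V\iota_*$.
\end{proof}

\section{Masses and hyperplane sections}\label{sec:mass}

Restriction to a hyperplane need not preserve semistability, so it turns an HN filtration into a filtration of a more general kind. Filtrations are normally used to bound the mass from above, as in \cite{Ike21}. The following lemma gives a bound from below. It rests on the familiar fact that the HN polygon of an object in a heart bounds the central charges of its subobjects (see \cite{Bay19,Ike21}).

\begin{lem}\label{lem:lower}
Let $(Z,\cP)$ be any pre-stability condition, and let $\phi_1>\dots>\phi_r$. If $Y$ has a filtration with factors $G_k\in\cP(\phi_k-1,\phi_k+1)$, then
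\[
\mass(Y)\geq\sum_k\re\bigl(e^{-i\pi\phi_k}Z(G_k)\bigr).
\]
\end{lem}

\begin{proof}
Put $f(a)=\sum_{\phi_k>a}Z(G_k)$. Let $g(a)$ be the sum of the central charges of the HN factors of $Y$ of phase greater than $a$. Choose $b$ below all $\phi_k$ and below all HN phases of $Y$. Integrating term by term gives
\begin{align*}
\pi\int_b^\infty\im\bigl(e^{-i\pi a}f(a)\bigr)\,da&=\sum_k\re\bigl(e^{-i\pi\phi_k}Z(G_k)\bigr)-\re\bigl(e^{-i\pi b}Z(Y)\bigr),\\
\pi\int_b^\infty\im\bigl(e^{-i\pi a}g(a)\bigr)\,da&=\mass(Y)-\re\bigl(e^{-i\pi b}Z(Y)\bigr).
\end{align*}
It is thus enough to compare the integrands at each $a$. After a rotation we may assume that $a=0$.

Cutting the given filtration after the last $k$ with $\phi_k>0$, we get a triangle $Y'\to Y\to Y''$ with
\[
Z(Y')=f(0),\qquad Y'\in\cP(>-1),\qquad Y''\in\cP(\leq1).
\]
Take cohomology with respect to the heart $\cP(0,1]$. Then $H^jY'=0$ for $j>1$, and $H^jY''=0$ for $j<0$. So $H^jY'\to H^jY$ is an isomorphism for $j<0$ and a monomorphism for $j=0$. As $\im Z$ is non-negative on the heart,
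\[
\im f(0)=\sum_{j\leq1}(-1)^j\im Z(H^jY')\leq\sum_{j\leq0}(-1)^j\im Z(H^jY)=\im g(0).\qedhere
\]
\end{proof}

From here on, masses refer to the pre-stability conditions of Theorem~\ref{thm:gepner}. The next two results hold in every degree.

\begin{thm}\label{thm:restriction}
Let $\iota\colon V'\to V$ be the inclusion of a good hyperplane in a good subspace. Then every $X\in\mf^\ZZ(F_N|_V)$ satisfies
\[
\mass(X)\leq\mass(\iota^*X).
\]
\end{thm}

\begin{proof}
Let $E\in\cP_V(\phi)$. Multiplication by an equation of $V'$ gives a triangle
\[
E\to\iota_*\iota^*E\to E(-1)[1].
\]
By Theorem~\ref{thm:gepner}(i), its third term has phase $\phi+2\beta$. Hence $\iota_*\iota^*E\in\cP_V[\phi,\phi+2\beta]$. The functor $\iota_*$ multiplies central charges by $1-\zeta^{-1}$, so it kills no semistable object. By Theorem~\ref{thm:gepner}(ii) it therefore preserves HN filtrations and adds $\beta$ to all phases. We deduce that
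\[
\iota^*E\in\cP_{V'}[\phi-\beta,\phi+\beta].
\]

Now let $E_k\in\cP_V(\phi_k)$ be the HN factors of $X$. As $\beta<1$, Lemma~\ref{lem:lower} applies to the filtration of $\iota^*X$ with factors $\iota^*E_k$. Since $Z(\iota^*E_k)=Z(E_k)$, it gives
\[
\mass(\iota^*X)\geq\sum_k\re\bigl(e^{-i\pi\phi_k}Z(E_k)\bigr)=\mass(X).\qedhere
\]
\end{proof}

\begin{cor}\label{cor:masssize}
Let $V$ be good, and let $X=(p,q)$ be a reduced matrix factorization of $F_N|_V$ of size $s$. There are integers $0<l_1,\dots,l_s<d$ with sum $\deg\det p$ such that
\[
\mass(X)\leq\sum_{k=1}^s|1-\zeta^{l_k}|\leq2s.
\]
\end{cor}

\begin{proof}
By Lemma~\ref{lem:bertini}, $V$ has a complete flag of good subspaces. If $V_1$ is its line, then $\mass(X)\leq\mass(X|_{V_1})$ by Theorem~\ref{thm:restriction}. The restriction $X|_{V_1}$ is reduced. By the graded Smith normal form it is a direct sum of $s$ factorizations $M_{j_k,l_k}$, and $\sum l_k=\deg\det p$.

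It remains to see that these summands are semistable for $\cP_{V_1}$. If $E,E'$ are semistable of phases $\phi>\phi'$, then $\Hom(E',E[1])$ is Serre dual to $\Hom(E,E'(-1))$, which vanishes by Theorem~\ref{thm:gepner}(i). So all HN filtrations on $V_1$ split, and indecomposable objects are semistable. Thus $\mass(M_{j,l})=|Z(M_{j,l})|=|1-\zeta^l|$.
\end{proof}

\section{Divisibility via lens spaces}\label{sec:lens}

We turn to the last step of the strategy, which does not involve stability conditions. Let $W$ be a non-zero form of degree $d$ whose critical locus has codimension $c$, and let $m=\lceil c/2\rceil$.

\begin{prop}\label{prop:divisible}
For every graded matrix factorization $X$ of $W$, the class $K_X$ is divisible by $(1-t)^m$ in $\ZZ[t]/(t^d-1)$.
\end{prop}

\begin{proof}
Restriction does not change $K_X$, so by Lemma~\ref{lem:bertini} we may assume that $W$ is smooth in $c$ variables. The Milnor fiber $T=\{W=1\}$ is then non-empty and $(c-2)$-connected \cite{Mil68}. The group $\mu_d$ of $d$-th roots of unity acts on it by scalars. We identify the representation ring of $\mu_d$ with $\ZZ[t]/(t^d-1)$.

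Write $X^0=\bigoplus S(l_j)$ and $X^1=\bigoplus S(l'_j)$. The matrix $p$ is invertible on $T$, and
\[
p(\xi x)=\mathrm{diag}(\xi^{l'_j})\;p(x)\;\mathrm{diag}(\xi^{-l_j}),\qquad\xi\in\mu_d.
\]
It is thus an isomorphism between the equivariant bundles on $T$ defined by the representations $\sum t^{l_j}$ and $\sum t^{l'_j}$.

Give the sphere $S^{2m-1}\subseteq\CC^m$ its standard free $\mu_d$-cell structure, with one orbit of cells in each dimension, and let $B$ be its $(2m-2)$-skeleton. Since $2m-2\leq c-1$, an equivariant map $B\to T$ can be constructed cell by cell. Hence $K_X$ vanishes in $K^0_{\mu_d}(B)=K^0(B/\mu_d)$. The lens space $S^{2m-1}/\mu_d$ arises from $B/\mu_d$ by attaching one cell of odd dimension, so the restriction map on $K^0$ is injective. Therefore $K_X$ vanishes in the $K$-theory of the lens space, which by \cite[\S2.7]{Ati67} is
\[
K^0(S^{2m-1}/\mu_d)=\ZZ[t]/\bigl(t^d-1,\,(1-t)^m\bigr).\qedhere
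\]
\end{proof}

\begin{rmk}
When $K_X$ is known explicitly, this elementary proposition can be used on its own. For example, let $W$ be irreducible of even degree with $m\geq2$, and suppose that $p$ has linear entries. Its cokernel is an Ulrich module \cite{BES17}, of rank $\rho$ say, and $K_X$ is a unit times $\rho d(1-t)$. Put $u=1-t$. The proposition says that $\rho d$ lies in the ideal $(u^{m-1},1+t+\dots+t^{d-1})$ of $\ZZ[t]$. Hence the coefficient of $u^{m-2}$ in
\[
\frac{\rho d}{1+t+\dots+t^{d-1}}=\rho\prod_{1\neq\xi\in\mu_d}\Bigl(1-\frac{u}{1-\xi}\Bigr)^{-1}
\]
is an integer. The $2$-adic valuation of $1-\xi$ is $1$ for $\xi=-1$ and at most $\frac12$ otherwise. So this coefficient has the same valuation as $\rho/2^{m-2}$, and $2^{m-2}$ divides $\rho$. This is the conjectured bound for such modules. No argument of this kind applies when $K_X=0$, as happens for the cone of any endomorphism.
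\end{rmk}

\section{Exponential bounds for cubics and quartics}\label{sec:main}

We can now apply the divisibility statement to an HN factor, and use the mass inequality to return to the given factorization.

\begin{thm}\label{thm:main}
Let $W\in S=\CC[x_1,\dots,x_n]$ be a non-zero form of degree $d\in\{3,4\}$. Let $c$ be the codimension of its critical locus in $\CC^n$, and let $m=\lceil c/2\rceil$.
\begin{enumerate}
\item Every reduced graded matrix factorization of $W$ of size $s\geq1$ satisfies
\[
s\geq3^{(m-1)/2}\quad\text{if }d=3,\qquad\qquad s\geq2^{(m-2)/2}\quad\text{if }d=4.
\]
\item If $W$ is irreducible, then every non-free graded maximal Cohen--Macaulay module $M$ over $S/(W)$ satisfies
\[
\rank M\geq3^{(m-3)/2}\quad\text{if }d=3,\qquad\qquad\rank M\geq2^{(m-5)/2}\quad\text{if }d=4.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $X=(p,q)$ be reduced of size $s\geq1$. By Lemma~\ref{lem:bertini} there is a subspace $V$ of dimension $c$ on which $W$ is smooth. The restriction $X|_V$ is reduced of size $s$, and so it is a non-zero object.

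The $d$-th powers of linear forms span the forms of degree $d$, so we can write $W|_V=\ell_1^d+\dots+\ell_N^d$. A common zero of the $\ell_j$ is a critical point of $W|_V$. Hence $(\ell_1,\dots,\ell_N)$ embeds $V$ into $\CC^N$ as a good subspace, with $F_N|_V=W|_V$.

Let $E$ be an HN factor of $X|_V$. Then $Z(E)\neq0$, and Proposition~\ref{prop:divisible} shows that $Z(E)\in(1-\zeta)^m\ZZ[\zeta]$. The ring $\ZZ[\zeta]$ consists of the Eisenstein or the Gaussian integers, so its non-zero elements have absolute value at least one. Together with Corollary~\ref{cor:masssize} this yields
\begin{equation}\label{eq:final}
|1-\zeta|^m\leq|Z(E)|\leq\mass(X|_V)\leq\sum_{k=1}^s|1-\zeta^{l_k}|,\qquad\sum_{k=1}^sl_k=\deg\det p.
\end{equation}
For $d=3$ we get $3^{m/2}\leq\sqrt3\,s$, and for $d=4$ we get $2^{m/2}\leq2s$. This proves (i).

In (ii) we may discard the free summands of $M$. Then $M$ is the cokernel of $p$ for a reduced factorization of positive size, and $\det p$ is a scalar multiple of $W^{\rank M}$ \cite[\S\S5--6]{Eis80}. Since $|1-\zeta^l|\leq l\,|1-\zeta|$, inequality \eqref{eq:final} gives $|1-\zeta|^{m-1}\leq d\cdot\rank M$, as claimed.
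\end{proof}

\begin{rmk}\label{rmk:otherdegrees}
The same proof works for $d=2$, where it returns the sharp classical bounds $s\geq2^{m-1}$ and $\rank M\geq2^{m-2}$. The degree matters only for the left-hand inequality in \eqref{eq:final}. For $d=6$ that inequality is useless because $|1-\zeta|=1$. For $d=5$ and $d\geq7$ our justification of it fails, because $\ZZ[\zeta]$ is dense in $\CC$.
\end{rmk}

A vector bundle $\mathcal E$ on a smooth complete intersection $Y$ is \textbf{arithmetically Cohen--Macaulay} (ACM) if $H^j(Y,\mathcal E(k))=0$ for all $k$ and all $0<j<\dim Y$. It \textbf{splits} if it is a direct sum of bundles $\mathcal O_Y(k)$. In the situation of the next corollary, the conjectured threshold is $2^e$.

\begin{cor}
Let $Y$ be a smooth complex projective hypersurface of positive dimension, and let $e=\lfloor(\dim Y-1)/2\rfloor$. If $Y$ is a cubic, then every ACM bundle of rank less than $3^{(e-1)/2}$ splits. If $Y$ is a quartic, then every ACM bundle of rank less than $2^{(e-3)/2}$ splits.
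\end{cor}

\begin{proof}
The module $\bigoplus_kH^0(Y,\mathcal E(k))$ of an ACM bundle is maximal Cohen--Macaulay, and it is free only if $\mathcal E$ splits. Apply Theorem~\ref{thm:main}(ii) with $c=\dim Y+2$, so that $m=e+2$.
\end{proof}

\begin{cor}
Let $s(W)$ be the least positive size of a reduced graded matrix factorization of $W$. There is an absolute constant $C$ such that all non-zero cubic and quartic forms satisfy
\[
\tfrac14c-1\leq\log_2s(W)\leq Cc.
\]
\end{cor}

\begin{proof}
The lower bound follows from Theorem~\ref{thm:main}(i). By a theorem of Schmidt \cite{Sch85,KLP}, a complex form of degree $d$ is a sum of $h\leq C_d\,c$ products of two forms of positive degree, with $C_d$ depending only on $d$. The tensor product of the corresponding factorizations of size one is reduced and has size $2^{h-1}$.
\end{proof}

\begin{cor}
Let $Y\subseteq\mathbb P^{n-1}$ be a smooth complete intersection of positive dimension, defined by $r\geq1$ forms with degrees in $\{2,3,4\}$. Every non-split ACM bundle on $Y$ has rank at least $8^{-r}\,2^{(n-r+1)/4}$.
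\end{cor}

\begin{proof}
Let $f_1,\dots,f_r$ be the equations, and let $M$ be the graded module of a non-split ACM bundle of rank $\rho$. It has infinite projective dimension over $S/(f_1,\dots,f_r)$. Consider the vectors $0\neq a\in\CC^r$ for which $M$, localized at the origin, has infinite projective dimension over the hypersurface defined by $\sum a_jf_j$. By the theory of support varieties \cite{AB00}, these vectors form, together with $0$, a non-zero closed cone. Since $M$ is graded, the cone is stable under $(a_j)\mapsto(\lambda^{\deg f_j}a_j)$ for $\lambda\in\CC^*$. Rescaling and letting $\lambda\to0$, we find such a vector for which $W=\sum a_jf_j$ is homogeneous.

The variety $Y$ is cut out by $W$ and $r-1$ further equations. As $Y$ is smooth, these further equations have no common zero on the singular locus of $\{W=0\}\subseteq\mathbb P^{n-1}$. So the critical locus of $W$ has codimension $c\geq n-r+1$.

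The minimal resolution of $M$ over $S/(W)$ is eventually given by a reduced factorization of some size $s\geq1$. By the standard construction of resolutions over a hypersurface, $2s$ is at most the sum of the Betti numbers of $M$ over $S$ \cite[\S\S6--7]{Eis80}. Modulo $n-r$ general linear forms, $M$ becomes a module of length $\rho\prod_j\deg f_j\leq4^r\rho$ over a polynomial ring in $r$ variables, with the same Betti numbers. The Koszul complex bounds their sum by $8^r\rho$. Finally, $2s\geq2^{c/4}$ by Theorem~\ref{thm:main} and Remark~\ref{rmk:otherdegrees}.
\end{proof}

\begin{thebibliography}{BDFIK16}

\bibitem[AB00]{AB00} L.~L. Avramov and R.-O. Buchweitz. Support varieties and cohomology over complete intersections. \emph{Invent. Math.}, 142, 2000.

\bibitem[ABS64]{ABS64} M.~F. Atiyah, R.~Bott, and A.~Shapiro. Clifford modules. \emph{Topology}, 3 (suppl.~1), 1964.

\bibitem[ALT26]{ALT26} A.~Aravena, P.~Liu, and J.~Tevelev. Gepner stability conditions on hypersurface categories. arXiv:2611.05350, 2026.

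\bibitem[Ati67]{Ati67} M.~F. Atiyah. \emph{$K$-theory}. Benjamin, New York, 1967.

\bibitem[Bay19]{Bay19} A.~Bayer. A short proof of the deformation property of Bridgeland stability conditions. \emph{Math. Ann.}, 375, 2019.

\bibitem[BDFIK16]{BDFIK16} M.~Ballard, D.~Deliu, D.~Favero, M.~U. Isik, and L.~Katzarkov. Resolutions in factorization categories. \emph{Adv. Math.}, 295, 2016.

\bibitem[BEH87]{BEH87} R.-O. Buchweitz, D.~Eisenbud, and J.~Herzog. Cohen--Macaulay modules on quadrics. In \emph{Singularities, representation of algebras, and vector bundles}, Lecture Notes in Math. 1273. Springer, 1987.

\bibitem[BES17]{BES17} M.~Bl\"aser, D.~Eisenbud, and F.-O. Schreyer. Ulrich complexity. \emph{Differential Geom. Appl.}, 55, 2017.

\bibitem[BFK14]{BFK14} M.~Ballard, D.~Favero, and L.~Katzarkov. A category of kernels for equivariant factorizations and its implications for Hodge theory. \emph{Publ. Math. IH\'ES}, 120, 2014.

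\bibitem[BGP73]{BGP73} I.~N. Bernstein, I.~M. Gelfand, and V.~A. Ponomarev. Coxeter functors, and Gabriel's theorem. \emph{Uspehi Mat. Nauk}, 28, 1973.

\bibitem[BGS87]{BGS87} R.-O. Buchweitz, G.-M. Greuel, and F.-O. Schreyer. Cohen--Macaulay modules on hypersurface singularities II. \emph{Invent. Math.}, 88, 1987.

\bibitem[Bri07]{Bri07} T.~Bridgeland. Stability conditions on triangulated categories. \emph{Ann. of Math.}, 166, 2007.

\bibitem[Bro16]{Bro16} M.~K. Brown. Kn\"orrer periodicity and Bott periodicity. \emph{Doc. Math.}, 21, 2016.

\bibitem[Bru81]{Bru81} W.~Bruns. The Eisenbud--Evans generalized principal ideal theorem and determinantal ideals. \emph{Proc. Amer. Math. Soc.}, 83, 1981.

\bibitem[DJW21]{DJW21} T.~Dyckerhoff, G.~Jasso, and T.~Walde. Generalised BGP reflection functors via the Grothendieck construction. \emph{Int. Math. Res. Not.}, 2021. arXiv:1901.06993.

\bibitem[Dyc11]{Dyc11} T.~Dyckerhoff. Compact generators in categories of matrix factorizations. \emph{Duke Math. J.}, 159, 2011.

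\bibitem[Eis80]{Eis80} D.~Eisenbud. Homological algebra on a complete intersection, with an application to group representations. \emph{Trans. Amer. Math. Soc.}, 260, 1980.

\bibitem[Erm21]{Erm21} D.~Erman. Matrix factorizations of generic polynomials. Preprint, 2021.

\bibitem[G\v{S}16]{GS16} M.~Groth and J.~\v{S}\v{t}ov\'{\i}\v{c}ek. Tilting theory for trees via stable homotopy theory. \emph{J. Pure Appl. Algebra}, 220, 2016.

\bibitem[HKS21]{HKS21} F.~Haiden, L.~Katzarkov, and C.~Simpson. Spectral networks and stability conditions for Fukaya categories with coefficients. arXiv:2112.13623, 2021.

\bibitem[Ike21]{Ike21} A.~Ikeda. Mass growth of objects and categorical entropy. \emph{Nagoya Math. J.}, 244, 2021.

\bibitem[Kle78]{Kle78} H.~Kleppe. Deformation of schemes defined by vanishing of Pfaffians. \emph{J. Algebra}, 53, 1978.

\bibitem[KLP21]{KLP} D.~Kazhdan, A.~Lampert, and A.~Polishchuk. Schmidt rank and singularities. Preprint, 2021.

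\bibitem[Kn\"o87]{Kno87} H.~Kn\"orrer. Cohen--Macaulay modules on hypersurface singularities I. \emph{Invent. Math.}, 88, 1987.

\bibitem[Li26]{Li26} C.~Li. A remark on stability conditions on smooth projective varieties. arXiv:2601.22994, 2026.

\bibitem[Liu21]{Liu21} Y.~Liu. Stability conditions on product varieties. \emph{J. Reine Angew. Math.}, 770, 2021.

\bibitem[Lur17]{Lur17} J.~Lurie. \emph{Higher algebra}. Manuscript, 2017.

\bibitem[Mil68]{Mil68} J.~Milnor. \emph{Singular points of complex hypersurfaces}. Ann. of Math. Studies 61. Princeton University Press, 1968.

\bibitem[MRR07]{MRR07} N.~Mohan Kumar, A.~P. Rao, and G.~V. Ravindra. Arithmetically Cohen--Macaulay bundles on hypersurfaces. \emph{Comment. Math. Helv.}, 82, 2007.

\bibitem[Ope26]{Ope26} OpenAI. A Gepner stability condition on every smooth quintic threefold. Preprint, github.com/openai/math, 2026.

\bibitem[Pol07]{Pol07} A.~Polishchuk. Constant families of t-structures on derived categories of coherent sheaves. \emph{Mosc. Math. J.}, 7, 2007.

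\bibitem[PV16]{PV16} A.~Polishchuk and A.~Vaintrob. Matrix factorizations and cohomological field theories. \emph{J. Reine Angew. Math.}, 714, 2016.

\bibitem[Sch85]{Sch85} W.~M. Schmidt. The density of integer points on homogeneous varieties. \emph{Acta Math.}, 154, 1985.

\bibitem[Tak05]{Tak05} A.~Takahashi. Matrix factorizations and representations of quivers I. arXiv:math/0506347, 2005.

\bibitem[Tod14]{Tod14} Y.~Toda. Gepner type stability conditions on graded matrix factorizations. \emph{Algebr. Geom.}, 1, 2014. arXiv:1302.6293.

\bibitem[Tri17]{Tri17} A.~Tripathi. Rank 3 arithmetically Cohen--Macaulay bundles over hypersurfaces. \emph{J. Algebra}, 478, 2017.

\bibitem[TV07]{TV07} B.~To\"en and M.~Vaqui\'e. Moduli of objects in dg-categories. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 40, 2007.

\bibitem[Wu26]{Wu26} D.~Wu. Construction of stability conditions on some Kuznetsov components. arXiv:2611.02388, 2026.

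\end{thebibliography}

\end{document}
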